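\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\del}{\partial}
\newcommand{\diag}{{\rm diag}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Toric gravitational instantons with Kasner ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider complete Ricci-flat four-manifolds with an isometric action of a two-torus whose axis is compact. Each of them is the complement of an orbit in a closed, simply connected toric four-manifold $X$, and is asymptotic to a Kasner metric. We show that the manifolds $X$ which occur are exactly those with $3|\tau(X)|\leq\chi(X)$, and that each occurs with every non-flat set of Kasner exponents. The proof rests on a correspondence between periodic axisymmetric harmonic maps and polystable parabolic structures. The cone singularities are removed by maximizing a renormalized energy over the semistable structures.
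\end{abstract}

\maketitle

\section{Introduction}

A gravitational instanton is a complete, non-compact, Ricci-flat four-manifold with quadratic curvature decay. Outside the hyperk\"ahler setting, a basic problem is to decide which manifolds carry one. Much of what is known concerns metrics invariant under the torus $T=\R^2/2\pi\Z^2$. For these the Einstein equations reduce to an axisymmetric harmonic map into the hyperbolic plane. The map is singular along the axis, and the axis is divided into intervals, called rods, over each of which a circle in $T$ collapses. One has to find the harmonic map, and then choose the lengths of the rods so that the metric has no cone singularities.

When the orbit space is a half-plane there is by now a substantial theory. Kunduri-Lucietti \cite{KL1,KL2}, following Weinstein \cite{We1,We2}, found the harmonic maps for asymptotically flat, ALE and ALF ends. After the explicit example of Chen-Teo \cite{CT}, Li-Sun \cite{LS1} removed the cone singularities for an infinite sequence of rod structures. They obtained asymptotically flat instantons with arbitrarily large second Betti number.

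In this paper we treat the case when the rods close up into a cycle. By a \emph{periodic toric instanton} we mean a complete, connected, non-compact Ricci-flat four-manifold with an effective isometric action of $T$ such that the stabilizers are connected, there is a fixed point, and the set of points with non-trivial stabilizer is compact. Nothing is assumed at infinity. We will see that the end is always exponentially close to a Kasner metric
\begin{equation}\label{eq: Kasner}
C\rho^{(\beta^2-1)/2}(d\rho^2+dz^2)+\rho^{1+\beta}dx_1^2+\rho^{1-\beta}dx_2^2,\qquad 0\leq\beta<1,
\end{equation}
so that the curvature decays quadratically. Here $x_1,x_2$ are linear coordinates on the Lie algebra of $T$. We let $\xi\in\RP^1$ be the direction of $\del/\del x_2$, and say that the end has type $(\beta,\xi)$. The Kasner exponents of \eqref{eq: Kasner} are $(2+2\beta,\,2-2\beta,\,\beta^2-1)/(\beta^2+3)$, and every non-flat triple has this form.

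To our knowledge the only examples so far are those of Khuri-Reiris-Weinstein-Yamada \cite{KRWY}, which are Riemannian versions of the periodic Schwarzschild solution of Myers \cite{My} and Korotkin-Nicolai \cite{KN}. They live on the complement of a torus in $S^4$, and on its cyclic covers. Their harmonic maps take values in a geodesic, so the equation is linear. Both Li-Sun \cite[Appendix A]{LS2} and Andersson-Dahl-Nilsson \cite{ADN} point to these examples as lying outside the class of ``proper'' instantons which they study. Which manifolds carry a periodic toric instanton, and with which Kasner exponents? The answer is a corollary of our main theorem.

\begin{cor}\label{cor: main}
Let $X$ be a closed, simply connected four-manifold. There is an effective action of $T$ on $X$, and a complete invariant Ricci-flat metric on the complement of a free orbit, if and only if $X$ is diffeomorphic to $S^4$, to $\#n(S^2\times S^2)$, or to
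\begin{equation*}
m\,\CP^2\,\#\,n\,\overline{\CP}{}^2\qquad\text{with }\ m\leq 2n+1\ \text{ and }\ n\leq 2m+1.
\end{equation*}
On each of these manifolds every $\beta\in[0,1)$ occurs.
\end{cor}

These are the toric manifolds whose signature and Euler characteristic satisfy $3|\tau|\leq\chi$. For example, $\CP^2$ occurs and $\CP^2\#\CP^2$ does not. The examples of \cite{KRWY} are all spin, with $\tau=0$. Passing to infinite cyclic covers, we also obtain complete Ricci-flat four-manifolds of infinite topological type which are not spin.

Write $X^\circ$ for the complement of a free orbit in $X$, and set
\begin{equation}\label{eq: colours}
a=(1,0),\qquad b=(0,1),\qquad c=(-1,-1).
\end{equation}

\begin{thm}\label{thm: main}
\begin{enumerate}
\item Every periodic toric instanton is equivariantly diffeomorphic to $X^\circ$ for a closed, simply connected toric four-manifold $X$, and is asymptotic to a metric \eqref{eq: Kasner}. Every two-sphere fixed by a circle in $T$ has self-intersection $-1$, $0$ or $1$.
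\item Let $X$ be a closed, simply connected toric four-manifold in which each circle stabilizer is generated by $a$, $b$ or $c$. Then for every $\beta\in[0,1)$ and $\xi\in\RP^1$, the manifold $X^\circ$ carries a periodic toric instanton with end of type $(\beta,\xi)$.
\end{enumerate}
\end{thm}

The first difficulty is that the harmonic map is defined on $\R^2\times S^1$. On $\R^3$, Weinstein bounds the distance to a model map by means of the positive Green's function. On $\R^2\times S^1$ there is no such function, and the harmonic map need not exist. We use instead the method developed by Collins-Jacob-Yau \cite{CJY} for Poisson metrics over punctured curves. The map is a harmonic metric on a flat bundle of rank two, and the rods and the Kasner end form a parabolic structure. We solve Dirichlet problems on an exhaustion, with boundary values given by a model which is an exact solution near infinity. Subharmonicity keeps the maximum of the distance to the model in a fixed compact set. If this maximum diverges, then the argument of Uhlenbeck-Yau \cite{UY} produces a destabilizing line. A Lorentzian antecedent of the resulting stability inequality is the flux obstruction of Peraza-Reiris \cite{PR}.

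The second difficulty is to remove the cone singularities. The logarithms of the cone angles are the derivatives of a renormalized energy with respect to the rod lengths, as is familiar from the black hole problem \cite{We1,HKWX}. We maximize this energy over the polytope of semistable lengths, and show that the maximum is interior. At the stability wall this holds because the map escapes to the destabilizing line. At the other faces it holds because a short rod has a large cone angle. The idea of controlling cone angles through degenerating rod structures is due to Li-Sun \cite{LS1}.

The paper is organized as follows. In Section~\ref{sec: reduction} we recall the dimension reduction and determine the geometry of the end. Section~\ref{sec: stability} introduces parabolic structures and the Chern-Weil formula, and in Section~\ref{sec: existence} we prove that stability implies existence. Section~\ref{sec: estimates} contains a sharp gradient estimate, from which the bound on self-intersections follows. The local identities used there do not involve the end. They may have counterparts in recent work on toric Einstein metrics, such as \cite{LS2,ADN}, and we claim no priority for them. In Section~\ref{sec: energy} we study the energy, and in Section~\ref{sec: proof} we prove the main results. Regularity at the axis is proved in the Appendix.

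Let us point out two things that we do not prove. We do not show that the metrics in Theorem~\ref{thm: main} are unique. Nor do we decide which torus actions with more than three circle stabilizers occur on the manifolds of Corollary~\ref{cor: main}.

\section{Dimension reduction and the geometry of the end}\label{sec: reduction}

Let $\HH$ be the space of positive definite quadratic forms on $\R^2$ of determinant one. With the metric $\frac12{\rm Tr}(\Phi^{-1}d\Phi)^2$ it is the hyperbolic plane of curvature $-1$, and its ideal boundary is $\RP^1$. For $v\neq0$, the function $b_v(\Phi)=\log\Phi(v,v)$ is a Busemann function, decreasing towards $[v]$. Thus
\begin{equation}\label{eq: Busemann}
|\nabla b_v|=1,\qquad \nabla^2b_v=g_{\HH}-db_v^2,\qquad b_v+b_w\geq0\ \text{ if }\det(v,w)=\pm1.
\end{equation}
For a line $\eta\in\RP^1$ we write $b_\eta$ for $b_v$, with a fixed choice of $v\in\eta$. We often identify a vector with the line it spans.

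We recall the reduction of the Einstein equations; see \cite{Har,KL1,LS1}. Let $g$ be a $T$-invariant Ricci-flat metric with a fixed point. Over the free part of the orbit space $B$ we can locally write $g=g_B+\rho\Phi$, where $\Phi$ takes values in $\HH$ and $\rho>0$ is harmonic on $(B,g_B)$. Where $d\rho\ne0$, let $z$ be a harmonic conjugate of $\rho$. Then
\begin{equation}\label{eq: metric}
g=e^{2\nu}(d\rho^2+dz^2)+\rho\Phi .
\end{equation}
A metric of this form is Ricci-flat if and only if
\begin{gather}
\nabla_\rho\Phi_\rho+\rho^{-1}\Phi_\rho+\nabla_z\Phi_z=0,\label{eq: harmonic}\\
\nu_\rho=\frac\rho4\left(|\Phi_\rho|^2-|\Phi_z|^2\right)-\frac1{4\rho},\qquad \nu_z=\frac\rho2\langle\Phi_\rho,\Phi_z\rangle.\label{eq: nu}
\end{gather}
Equation \eqref{eq: harmonic} says that $\Phi$ is an axisymmetric harmonic map on $\R^3$ minus the axis. It implies that \eqref{eq: nu} is integrable, and that
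\begin{equation}\label{eq: Gauss}
\nu_{\rho\rho}+\nu_{zz}=\tfrac14\left(\rho^{-2}-|d\Phi|^2\right).
\end{equation}

We work on the flat manifold $\cC=\R^2\times\R/\Z$, with Laplacian $\Delta$ and measure $dV=\rho\,d\rho\,dz$. All maps are axisymmetric and defined off the axis $\{\rho=0\}$. We use the following standard facts without comment. The distance between two harmonic maps to $\HH$ is subharmonic, as are $b_v(\Phi)$ and $|d\Phi|^2$. A subharmonic function which is bounded above near the axis extends subharmonically across it. A bounded subharmonic function on $\cC$ is constant. Finally, a harmonic map from a ball of radius $R$ into a ball of radius $D$ in $\HH$ has $|d\Phi|\leq C(D)/R$ at the center \cite{Ch}.

Set
\begin{equation*}
I(\rho)=\int_0^1|\Phi_\rho|^2dz,\qquad F(\rho)=\int_0^1|\Phi_z|^2dz.
\end{equation*}
Pairing \eqref{eq: harmonic} with $\rho^2\Phi_\rho$ and integrating in $z$ gives
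\begin{equation}\label{eq: Pohozaev}
\left(\rho^2(I-F)\right)'=-2\rho F.
\end{equation}

\begin{lem}\label{lem: end}
Let $\Phi$ be harmonic, with $\int_1^\infty\rho F\,d\rho<\infty$. Then there is a geodesic $\gamma$, of constant speed $\beta\geq0$, such that $\Phi$ approaches $\gamma(\log\rho)$ exponentially in $\rho$, with all derivatives. Moreover $\nu$ is periodic, and \eqref{eq: metric} is exponentially asymptotic to a metric of the form \eqref{eq: Kasner} with this value of $\beta$.
\end{lem}

\begin{proof}
Fix $\rho$, and let $d(z)$ be the distance from $\Phi(\rho,z)$ to $\Phi(\rho,0)$. Then $d\leq\sqrt F$ and $(d^2/2)_{zz}\geq|\Phi_z|^2-d\,|\nabla_z\Phi_z|$. Integrating over the circle gives $F\leq\int_0^1|\nabla_z\Phi_z|^2dz$. The Bochner formula for the Jacobi field $\Phi_z$ now yields $F''+\rho^{-1}F'\geq2F$. Since $\liminf_{\rho\to\infty}F=0$, the maximum principle gives $F\leq Ce^{-\rho}$.

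By \eqref{eq: Pohozaev}, $I$ is bounded for $\rho\geq 1$. Interior estimates then bound $d\Phi$ and its derivatives, and the Jacobi equation shows that $\Phi_z$ and its derivatives are $O(e^{-\rho/2})$. The curve $t\mapsto\Phi(e^t,0)$ therefore has acceleration $-\rho^2\nabla_z\Phi_z=O(\rho^2e^{-\rho/2})$. On vectors of bounded length, the time $t$ geodesic flow has Lipschitz constant at most $e^{C|t|}=\rho^C$. So the velocity of the curve, flowed back to time zero, converges exponentially in $\rho$, and its limit defines $\gamma$.

The period $\int_0^1\nu_z\,dz$ is independent of $\rho$ and tends to zero, so it vanishes. The last claim follows from \eqref{eq: nu}.
\end{proof}

We will need some topology, due to Orlik-Raymond \cite{OR}. Closed, simply connected toric four-manifolds $X$ correspond to cyclic sequences $v_1,\dots,v_N$, $N\geq2$, of vectors in $\Z^2$ up to sign, in which consecutive terms form a basis. The orbit space is a polygon, the stabilizers are connected, and $v_j$ fixes the sphere $\Sigma_j$ lying over the $j$-th side. These spheres generate $H_2(X,\Z)$, and for a suitable orientation
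\begin{equation}\label{eq: topology}
\begin{gathered}
\Sigma_j^2=\det(v_{j-1},v_j)\det(v_j,v_{j+1})\det(v_{j+1},v_{j-1}),\\
\chi(X)=N,\qquad 3\tau(X)=\sum_j\Sigma_j^2 .
\end{gathered}
\end{equation}
The last identity is the formula for $p_1$ in \cite{DJ}. The manifold $X$ is a connected sum of copies of $S^4$, $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. It is therefore determined up to diffeomorphism by $\chi$, $\tau$ and the parity of its intersection form.

\begin{prop}\label{prop: structure}
A periodic toric instanton $(M,g)$ is equivariantly diffeomorphic to some $X^\circ$. After scaling $g$, the functions $(\rho,z)$ identify the interior of $B$ with $(0,\infty)\times\R/\Z$, and $\int_1^\infty\rho F\,d\rho<\infty$.
\end{prop}

\begin{proof}
The orbit space $B$ is a non-compact surface with compact, non-empty boundary. Its fundamental group is free, and is a quotient of $\pi_1(M)$. Finitely generated subgroups of $\pi_1(M)$ have polynomial growth \cite{Mi}, so $\pi_1(B)$ is cyclic and $B\cong S^1\times[0,\infty)$. The action is then determined by the stabilizers along $\del B$ \cite{OR}, which proves the first claim.

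By \eqref{eq: Gauss}, the metric $\hat g=\rho\,g_B$ has curvature
\begin{equation*}
\hat K=\tfrac14\left(|d\Phi|_{\hat g}^2+|d\log\rho|_{\hat g}^2\right).
\end{equation*}
We show that $\hat g$ is complete on the end of $B$, using an argument modeled on \cite{FC}. If it is not, then minimizing the distance from a fixed circle to infinity gives a divergent minimizing geodesic of finite length. Let $r=e^{-x}$ be the length remaining along it. The second variation inequality, with test function $r^{1/2}\phi(x)$, reads
\begin{equation*}
\int(\del_x\log\rho)^2\phi^2dx\leq\int\left(\phi^2+4\phi_x^2\right)dx.
\end{equation*}
Hence $\int_{x_0}^x(\del_x\log\rho)^2\leq x+C$, and so $|\log\rho|\leq x+C'$. Then $\rho\geq r/C$, and the $g_B$-length $\int\rho^{-1/2}dr$ of the geodesic is finite. This contradicts the completeness of $g$.

A complete annular end of non-negative curvature is conformally a punctured disk, and satisfies the Cohn-Vossen inequality \cite{Hu}. Since the interior of $B$ carries the non-constant positive harmonic function $\rho$, it is conformally $\{0<|w|<1\}$. As $\rho$ vanishes on $\del B$, it is a multiple of $-\log|w|$. We scale $g$ so that $z$ has period one. The Cohn-Vossen inequality on $\{\rho\geq R\}$ gives
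\begin{equation*}
0\leq\int_0^1\del_\rho\left(\nu+\tfrac12\log\rho\right)(R,z)\,dz=\frac{R^2(I-F)(R)+1}{4R}.
\end{equation*}
The last claim now follows from \eqref{eq: Pohozaev}.
\end{proof}

\section{Parabolic structures, stability, and the Chern-Weil formula}\label{sec: stability}

We think of $\Phi$ as a metric on the trivial flat bundle $\R^2$, whose flat subbundles are the lines $\eta\in\RP^1$. In this section we prescribe the growth of $\Phi$, and assign a degree to each line.

\begin{defn}
A \emph{rod structure} is a non-constant, piecewise constant function $v$ on $\R/\Z$, with values in $\Z^2/\pm$, whose values on the two sides of each jump form a basis. The jumps are called \emph{corners}, and the intervals between them \emph{rods}. A \emph{parabolic structure} is a triple $\Pi=(v,\beta,\xi)$ with $\beta\geq0$ and $\xi\in\RP^1$. It determines the measure $\mu=v_*dz+\beta\delta_\xi$ on $\RP^1$, and we set
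\begin{equation*}
\deg\eta=2\mu(\{\eta\})-(1+\beta).
\end{equation*}
We say $\Pi$ is \emph{stable} if $\deg\eta<0$ for all $\eta$, and \emph{semistable} if $\deg\eta\leq0$ for all $\eta$. It is \emph{split} if $\mu$ consists of two atoms of equal mass, and \emph{polystable} if it is stable or split.
\end{defn}

Since $v$ is not constant, a polystable structure has $\beta<1$.

For $s\geq0$, let $\pi^s_\eta:\HH\to\HH$ move each point a distance $s$ towards $\eta$. This map is $1$-Lipschitz. Fix $o\in\HH$, let $\lambda(z)$ be the distance from $z$ to the corners, and put
\begin{equation*}
\Theta=\pi_{v(z)}^{\log^+(\lambda(z)/\rho)}(o)\quad\text{for }\rho\leq1,\qquad \Theta=\pi_\xi^{\beta\log\rho}(o)\quad\text{for }\rho\geq1.
\end{equation*}

\begin{defn}
A map $\Phi$ is \emph{tamed by $\Pi$} if $d(\Phi,\Theta)$ is bounded.
\end{defn}

Consider a corner, placed at $z=0$, with vector $p$ on its left and $q$ on its right. We use the coordinates
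\begin{equation*}
\rho=r_1r_2,\qquad z=\tfrac12(r_1^2-r_2^2),\qquad s_0=\log(r_1/r_2)=\sinh^{-1}(z/\rho).
\end{equation*}
The function $s_0$ is harmonic, with $|\nabla s_0|=1/\rho$. The map $\diag(e^{s_0},e^{-s_0})$, written in the basis $p,q$, describes flat $\R^4$. Two horoballs with different centers have bounded intersection. Hence, near the corner and the two open rods next to it, tameness is equivalent to
\begin{equation}\label{eq: tame}
b_p(\Phi)\leq s_0+C,\qquad b_q(\Phi)\leq-s_0+C.
\end{equation}
In the same way, tameness at infinity means that $b_\xi(\Phi)\leq-\beta\log\rho+C$ and $b_\eta(\Phi)\leq\beta\log\rho+C$ for some $\eta\neq\xi$.

In the basis $p,q$, write
\begin{equation}\label{eq: Fermi}
\Phi=\begin{pmatrix}e^{s}\cosh\delta&\sinh\delta\\ \sinh\delta&e^{-s}\cosh\delta\end{pmatrix},\qquad s=s_0+u,
\end{equation}
and define $\sigma$ by $e^{2\nu}(d\rho^2+dz^2)=e^{2\sigma}(dr_1^2+dr_2^2)$. The next result is local. Statements of this type go back to \cite{We1,LT}; see also \cite{LS1}. A proof is given in the Appendix.

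\begin{prop}\label{prop: regularity}
Let $\Phi$ be harmonic and tame. Near the corner and the two adjacent open rods, $u$ and $\delta$ are Lipschitz in $(\rho,z)$, and $u$, $\delta/\rho$, $\sigma$ are smooth functions of $(r_1^2,r_2^2)$. The quantities
\begin{equation*}
\theta_p=(u/2-\sigma)|_{r_1=0},\qquad\theta_q=(-u/2-\sigma)|_{r_2=0}
\end{equation*}
are constant.
\end{prop}

Thus each rod carries a number $\theta$, and the metric \eqref{eq: metric} has cone angle $2\pi e^\theta$ along it. We will use the formulae
\begin{equation}\label{eq: angles}
2\theta=\lim_{\rho\to0}\left(b_{v(z)}(\Phi)-\log\rho-2\nu\right),\qquad \theta_p-\theta_q=\lim_{(\rho,z)\to0}\left(b_p(\Phi)-s_0\right).
\end{equation}
We call $\Phi$ \emph{balanced} if $\theta_p=\theta_q$ at every corner.

\begin{cor}\label{cor: dictionary}
Lemma~\ref{lem: end} applies to every tame harmonic map. A balanced harmonic map tamed by $(v,\beta,\xi)$ defines a periodic toric instanton with end of type $(\beta,\xi)$. Conversely, the map $\Phi$ of a periodic toric instanton is tame and balanced.
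\end{cor}

\begin{proof}
Since $|d\Theta|\leq C/\rho$, the gradient estimate on balls of radius $\rho/2$ in $\R^3$ gives $|d\Phi|\leq C/\rho$. By \eqref{eq: Pohozaev}, $\int_1^\infty\rho F\,d\rho<\infty$. Tameness forces the geodesic of Lemma~\ref{lem: end} to have speed $\beta$, and to end at $\xi$ if $\beta>0$.

If $\Phi$ is balanced, choose the constant in $\nu$ so that every $\theta$ vanishes. Near a corner and its two rods,
\begin{equation*}
g=e^{2\sigma}(dr_1^2+dr_2^2)+A_1r_1^2d\phi_1^2+A_2r_2^2d\phi_2^2+A_3r_1^2r_2^2\,d\phi_1d\phi_2 .
\end{equation*}
The coefficients are smooth in $(r_1^2,r_2^2)$, and $A_i=e^{2\sigma}$ on $\{r_i=0\}$ for $i=1,2$. This is a smooth metric on an open subset of $\R^4$. Completeness follows from Lemma~\ref{lem: end}.

Conversely, let $g$ be a periodic toric instanton. Tameness at infinity follows from Proposition~\ref{prop: structure} and Lemma~\ref{lem: end}. At a fixed point take normal coordinates, with radii $R_1,R_2$ in the two invariant planes, and put $R^2=R_1^2+R_2^2$. Then
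\begin{equation*}
\rho=R_1R_2(1+O(R^2)),\qquad z=\tfrac12(R_1^2-R_2^2)+O(R^4),
\end{equation*}
and $\Phi$ is at bounded distance from $\diag(R_1/R_2,R_2/R_1)$. This gives \eqref{eq: tame}. At the other points of $\del B$ the function $\rho$ is a defining function, and \eqref{eq: tame} is immediate. Since $g$ is smooth, every $\theta$ vanishes.
\end{proof}

The degree can be computed from a tame map. Let $\cT(\Phi)$ denote the tension field, which is the left hand side of \eqref{eq: harmonic}.

\begin{prop}[The Chern-Weil formula]\label{prop: CW}
Let $\Phi$ be smooth and tamed by $\Pi$, with $\cT(\Phi)\in L^1$. Let $d\Phi^\perp$ be the component of $d\Phi$ orthogonal to $\nabla b_\eta$. Then
\begin{equation*}
\deg\eta=-\int_{\cC}\langle\cT(\Phi),\nabla b_\eta\rangle\,dV-\int_{\cC}|d\Phi^\perp|^2dV.
\end{equation*}
In particular, if $\Phi$ is harmonic then $\Pi$ is polystable.
\end{prop}

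\begin{proof}
By \eqref{eq: Busemann}, $\Delta b_\eta(\Phi)=\langle\cT(\Phi),\nabla b_\eta\rangle+|d\Phi^\perp|^2$. Let $\bar b(\rho)$ be the average of $b_\eta(\Phi)$ in $z$. Then $\rho\bar b'$ has limits, possibly infinite, at $0$ and $\infty$, and their difference is the integral of $\Delta b_\eta(\Phi)$.

Let $m$ be the total length of the rods with direction $\eta$. By tameness, $\bar b=(2m-1)\log\rho+O(1)$ as $\rho\to0$. As $\rho\to\infty$ we have $\bar b=\pm\beta\log\rho+O(1)$, with the minus sign when $\eta=\xi$. So the difference of the limits is $-\deg\eta$.

If $\Phi$ is harmonic, it follows that $\deg\eta\leq0$. If equality holds then $d\Phi^\perp=0$, so $\Phi$ takes values in a geodesic ending at $\eta$. Then $\mu$ is supported on the ends of this geodesic, and $\Pi$ is split.
\end{proof}

We end this section with the linear solutions. Let $G$ be the Green's function of $\cC$, normalized so that $G+1/(2|x|)$ is smooth at the origin and $G=\log\rho+o(1)$ at infinity. Define
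\begin{equation*}
U_\eta(\rho,z)=\int_0^1G(\rho,z-z')\left(2\cdot{\bf 1}_{\{v(z')\in\eta\}}-1\right)dz'.
\end{equation*}
Up to smooth functions, $U_\eta$ equals $\log\rho$ along the rods with direction $\eta$, it equals $\pm s_0$ at their endpoints, and it equals $-\log\rho$ along the rest of the axis. If $\Pi$ is split, with rod vectors $p$ and $q$, then for every $t\in\R$
\begin{equation}\label{eq: split}
\Phi=\diag\left(e^{U_p+t},e^{-U_p-t}\right)
\end{equation}
is a tame harmonic map.

\section{Constructing a limit}\label{sec: existence}

In this section we carry the argument of \cite{CJY} over to our setting.

\begin{thm}\label{thm: KH}
There is a harmonic map tamed by $\Pi$ if and only if $\Pi$ is polystable. If $\Pi$ is stable, the map is unique.
\end{thm}

We begin with a formula. Let $\Phi_0$ be smooth and $\Phi$ harmonic. Write $\Phi=\exp_{\Phi_0}(d\cdot e)$, where $d=d(\Phi_0,\Phi)$ and $|e|=1$. Let $\perp$ denote the component normal to the geodesic from $\Phi_0$ to $\Phi$. Then
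\begin{equation}\label{eq: distance}
\Delta(d^2/2)=Q-d\,\langle\cT(\Phi_0),e\rangle,
\end{equation}
where
\begin{equation*}
Q=|\nabla d|^2+d\tanh d\,|d\Phi_0^\perp|^2+d\sinh d\cosh d\,\left|\nabla e+\tanh d\;d\Phi_0^\perp\right|^2.
\end{equation*}
Indeed, a normal Jacobi field with end values $Y_0,Y_1$ has index form $(Y_0^2+Y_1^2)\coth d-2Y_0Y_1/\sinh d$. Its initial derivative is $\nabla e=(Y_1-Y_0\cosh d)/\sinh d$, and eliminating $Y_1$ gives the formula.

\begin{proof}[Proof of Theorem~\ref{thm: KH}]
By Proposition~\ref{prop: CW} and \eqref{eq: split}, we may assume that $\Pi$ is stable.

\emph{The model.} Near each corner let $\Phi_0=\diag(e^{s_0},e^{-s_0})$. Along a rod, use upper half-plane coordinates $x+iy$ on $\HH$ in which the rod direction is $\infty$. For both of the adjacent corner models, $x$ is constant and $\log(\rho y)$ is smooth across the rod. We interpolate these two functions with a cutoff depending on $z$. The components of the tension field are
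\begin{equation}\label{eq: tension}
y^{-1}\left(\Delta x-2\nabla x\cdot\nabla\log y\right),\qquad\Delta\log y+y^{-2}|\nabla x|^2,
\end{equation}
and these are bounded. Extend $\Phi_0$ smoothly so that $\Phi_0=\Theta$ for $\rho\geq2$. Then $\Phi_0$ is tame, and $\cT_0=\cT(\Phi_0)$ is bounded and vanishes for $\rho\geq2$.

\emph{The exhaustion.} By Hamilton's solution of the Dirichlet problem \cite{Ham}, there is a unique harmonic map $\Phi_k$ on $\{1/k\leq\rho\leq k\}$ which equals $\Phi_0$ on the boundary. It is axisymmetric by uniqueness. Define $d_k,e_k,Q_k$ as above, and extend them by zero. Then $\Delta d_k\geq-|\cT_0|$ weakly on $\cC$. In particular $d_k$ is subharmonic on $\{\rho>2\}$, and so attains its maximum $m_k$ at a point of $\{\rho\leq2\}$. If $m_k$ has a bounded subsequence, then interior estimates give a tame harmonic limit. We suppose that $m_k\to\infty$, and find a destabilizing line.

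\emph{The destabilizing line.}Put $f_k=d_k/m_k\leq1$. Integrating \eqref{eq: distance} gives
\begin{equation}\label{eq: UY}
\frac1{m_k}\int Q_k\,dV=\int\langle\cT_0,f_ke_k\rangle\,dV\leq C.
\end{equation}
Hence $\int|\nabla f_k|^2\leq C/m_k$, and a subsequence of $f_k$ converges in $L^2_{loc}(\cC)$ to a constant. The mean value inequality at the maximum point shows that this constant is $1$. Since $d\sinh d\cosh d\geq d^2$, inequality \eqref{eq: UY} also gives
\begin{equation*}
\nabla(f_ke_k)+f_k\tanh d_k\;d\Phi_0^\perp\longrightarrow0\quad\text{in }L^2.
\end{equation*}
After passing to a further subsequence, $f_ke_k$ converges almost everywhere, and weakly in $W^{1,2}_{loc}$ off the axis, to a unit section $e$ with
\begin{equation}\label{eq: flat}
\nabla e+d\Phi_0^\perp=0.
\end{equation}
Here $\perp$ is now taken with respect to $e$. Equation \eqref{eq: flat} says that the endpoint of the ray from $\Phi_0$ in the direction $e$ has weak derivative zero. This endpoint is therefore a constant $\eta\in\RP^1$, and $e=-\nabla b_\eta$. Apply Fatou's lemma in \eqref{eq: UY}, keeping only the second term of $Q_k$. We obtain
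\begin{equation*}
\int|d\Phi_0^\perp|^2dV\leq-\int\langle\cT_0,\nabla b_\eta\rangle\,dV.
\end{equation*}
By the Chern-Weil formula $\deg\eta\geq0$, contradicting stability.

\emph{Uniqueness.} The distance between two tame harmonic maps $\Phi_0,\Phi$ is bounded and subharmonic, hence constant. If it is positive, then \eqref{eq: distance} gives $d\Phi_0^\perp=0$ and $\nabla e=0$. As above, $e=-\nabla b_\eta$ for some $\eta$, and the Chern-Weil formula gives $\deg\eta=0$. This is impossible.
\end{proof}

\section{A priori estimates}\label{sec: estimates}

The estimates of this section do not depend on the lengths of the rods. Throughout, $\Phi$ is a tame harmonic map. Let $J$ be the complex structure of $\HH$, and set $h_\pm=\rho^2|\Phi_\rho\pm J\Phi_z|^2$.

\begin{prop}\label{prop: Schwarz}
We have $h_\pm<1$. In particular $|d\Phi|<1/\rho$ and $\int_0^\infty\rho F\,d\rho\leq1$.
\end{prop}

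\begin{proof}
Let $Z=\rho(\Phi_\rho+J\Phi_z)$, $h=h_+=|Z|^2$, and
\begin{equation*}
\kappa=\langle\Phi_\rho,J\Phi_z\rangle=\frac{h_+-h_-}{4\rho^2}.
\end{equation*}
Equation \eqref{eq: harmonic} is equivalent to
\begin{equation}\label{eq: CR}
\nabla_\rho Z-J\nabla_zZ=J\Phi_z.
\end{equation}
Apply $\nabla_\rho+J\nabla_z$ to both sides. Since $[\nabla_\rho,\nabla_z]=-\kappa J$, we get
\begin{equation*}
\nabla_\rho^2Z+\nabla_z^2Z=\rho^{-1}J\nabla_zZ+\kappa Z.
\end{equation*}
Where $Z\neq0$, write $\nabla Z=\frac12(d\log h)Z+(\omega_1d\rho+\omega_2dz)JZ$. From \eqref{eq: CR},
\begin{gather*}
\langle J\nabla_zZ,Z\rangle=\tfrac12h_\rho-\rho\left(\kappa+|\Phi_z|^2\right),\\
|\nabla Z|^2-|\Phi_z|^2=2\langle\nabla_\rho Z,J\nabla_zZ\rangle=\omega_1h_z-\omega_2h_\rho .
\end{gather*}
Combining these identities,
\begin{equation}\label{eq: h}
h_{\rho\rho}+h_{zz}-\rho^{-1}h_\rho-2(\omega_1h_z-\omega_2h_\rho)=2\kappa\,(h-1).
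\end{equation}
Replacing $J$ by $-J$ gives the corresponding equation for $h_-$.

By Proposition~\ref{prop: regularity}, $h_\pm\to1$ uniformly at the axis. By Lemma~\ref{lem: end}, $h_\pm\to\beta^2<1$ at infinity. Suppose that $H=\sup\max(h_+,h_-)>1$. This supremum is attained off the axis, say by $h=h_+$. Near any point where $h=H$, the right hand side of \eqref{eq: h} is at least $-C(H-h)$, because $h_-\leq H$. By the strong maximum principle $\{h=H\}$ is open, so $h$ is constant, which is absurd. Hence $h_\pm\leq1$.

Equation \eqref{eq: h} is linear in $1-h$, so the strong maximum principle also gives $h_\pm<1$. The remaining claims follow from $h_++h_-=2\rho^2|d\Phi|^2$ and \eqref{eq: Pohozaev}.
\end{proof}

\begin{prop}\label{prop: obstruction}
If $\Phi$ is balanced, then any three consecutive rod vectors satisfy $|\det(v_{j-1},v_{j+1})|\leq1$.
\end{prop}

\begin{proof}
We work along the $j$-th rod. Put
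\begin{equation*}
f=\rho\,\Phi(v_{j-1},v_{j-1}),\qquad\alpha=\frac{\Phi(v_{j-1},v_j)}{\Phi(v_j,v_j)}.
\end{equation*}
These are smooth functions of $(\rho^2,z)$, with $f>0$. In the upper half-plane model determined by the basis $v_{j},v_{j-1}$, the map $\Phi$ is given by $y=\rho/f$ and $x=\rho^2\alpha/f^2+O(\rho^4)$. In the orthonormal frame $y\del_x,y\del_y$,
\begin{equation*}
\rho(\Phi_\rho\pm J\Phi_z)=\frac{\rho(2\alpha\pm f_z)}f+i\left(1-\frac{\rho f_\rho}f\pm\rho^2f\left(\frac{\alpha}{f^2}\right)_z\right)+O(\rho^3).
\end{equation*}
At $\rho=0$, the vanishing of the second expression in \eqref{eq: tension} says that $f(2f_{\rho\rho}+f_{zz})=f_z^2+4\alpha^2$. It follows that $Y_\pm=(1-h_\pm)/\rho^2$ is a smooth function of $(\rho^2,z)$, and that on the rod
\begin{equation}\label{eq: Y}
Y_\pm=-f^{-1}\del_z(f_z\pm2\alpha).
\end{equation}

We claim that $Y_\pm>0$ on the open rod. Near it, $\kappa$ and $\Phi_z$ are bounded. The components of \eqref{eq: CR} are
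\begin{equation*}
h\omega_1=\tfrac12h_z+\langle\Phi_z,Z\rangle,\qquad h\omega_2=-\tfrac12h_\rho+\rho\left(\kappa+|\Phi_z|^2\right),
\end{equation*}
so $\omega_1=O(1)$ and $\omega_2=O(\rho)$. For $Y=Y_+$, equation \eqref{eq: h} becomes
\begin{equation*}
Y_{\rho\rho}+3\rho^{-1}Y_\rho+Y_{zz}=2\omega_1Y_z-2\omega_2Y_\rho+\left(2\kappa-4\omega_2/\rho\right)Y.
\end{equation*}
The left hand side is the Laplacian of $\R^4\times\R$, and the coefficients on the right are bounded. Since $Y>0$ off the axis, the claim follows from the strong maximum principle. The same argument applies to $Y_-$.

Write $v_{j-1}=nv_j\pm v_{j+1}$, so that $|n|=|\det(v_{j-1},v_{j+1})|$. Since $\Phi$ is balanced, $u$ vanishes at each corner. By \eqref{eq: Fermi}, the pair $(f_z,\alpha)$ tends to $(2,0)$ at the left end of the rod, and to $(-2,n)$ at the right end. By \eqref{eq: Y}, the functions $f_z\pm2\alpha$ are strictly decreasing. Thus $-2\pm2n<2$, and $|n|\leq1$.
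\end{proof}

The next lemma controls $\Phi$ in terms of its value $P=\Phi(1,0)$ at one point.

\begin{lem}\label{lem: upper}
There is an absolute constant $C$ such that, for every $\eta$,
\begin{equation*}
b_\eta(\Phi)-b_\eta(P)\leq\begin{cases}U_\eta+C&\text{for }\rho\leq1,\\ \pm\beta\log\rho+C&\text{for }\rho\geq1,\end{cases}
\end{equation*}
where the minus sign is taken when $\eta=\xi$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop: Schwarz}, $\Phi$ oscillates by at most $1$ on each circle $\{\rho=R\}$ with $R\geq1$. The function $b_\eta(\Phi)-U_\eta$ is subharmonic, and is bounded above near the axis by tameness. Since $|U_\eta|\leq C$ on $\{\rho=1\}$, the first bound follows from the maximum principle. For the second, the average of $b_\eta(\Phi)$ in $z$ is convex in $\log\rho$, with limiting slope $\pm\beta$.
\end{proof}

\section{The renormalized energy}\label{sec: energy}

From now on we fix $\beta\in[0,1)$, $\xi$ and $N$. We consider only rod structures with at most $N$ corners whose values, which we call \emph{colors}, are among the vectors \eqref{eq: colours}. Any two colors form a basis, so this class is preserved when rods shrink to points, provided two colors remain. We write $v_k\to v$ if the measure of $\{v_k\neq v\}$ tends to zero. For stable $v$, let $\Phi_v$ be the map given by Theorem~\ref{thm: KH}, and let $P_v=\Phi_v(1,0)$.

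Let $\cA$ be the set of locally Lipschitz maps on $\{\rho>0\}$ which are at bounded distance from $\Theta$ on $\{\rho\geq1\}$. It does not depend on $v$. For $\Phi\in\cA$ and $\epsilon\leq1\leq R$, set
\begin{equation*}
\begin{aligned}
E_v^{\epsilon,R}(\Phi)=\frac12\int_{\epsilon<\rho<R}|d\Phi|^2dV&+\int_0^1b_{v(z)}(\Phi(\epsilon,z))\,dz-\frac12\log\epsilon\\
&+\beta\int_0^1b_\xi(\Phi(R,z))\,dz+\frac{\beta^2}2\log R.
\end{aligned}
\end{equation*}
Let $W=\nabla b_{v(z)}$ for $\rho<1$, and $W=-\beta\nabla b_\xi$ for $\rho>1$. Completing the square gives
\begin{equation}\label{eq: square}
\begin{aligned}
E_v^{\epsilon,R}(\Phi)={}&\int_0^1(b_{v(z)}+\beta b_\xi)(\Phi(1,z))\,dz\\
&+\frac12\int_{\epsilon<\rho<R}\left(\left|\Phi_\rho-\frac W\rho\right|^2+|\Phi_z|^2\right)dV.
\end{aligned}
\end{equation}
So $E^{\epsilon,R}_v$ increases to a limit $E_v$ as $\epsilon\to0$ and $R\to\infty$. We define
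\begin{equation*}
\cE(v)=\inf_{\Phi\in\cA}E_v(\Phi).
\end{equation*}

\begin{lem}\label{lem: extension}
Let $\Phi\in\cA$, and let $v,v'$ be rod structures. For almost every $\epsilon<1$ there is a map $\Phi'\in\cA$, tamed by $(v',\beta,\xi)$, with
\begin{equation*}
E_{v'}(\Phi')\leq E_v(\Phi)+\int_0^1(b_{v'(z)}-b_{v(z)})(\Phi(\epsilon,z))\,dz+\epsilon^2F(\epsilon)+2N\epsilon.
\end{equation*}
Moreover, $\cE(v)\leq C$ for a constant independent of $v$.
\end{lem}

\begin{proof}
Let $\lambda$ be the distance to the corners of $v'$. Put $\Phi'=\Phi$ for $\rho\geq\epsilon$. For $\rho<\epsilon$ put
\begin{equation*}
\Phi'=\pi^s_{v'(z)}(\Phi(\epsilon,z)),\qquad s=\log^+\frac{\min(\epsilon,\lambda)}\rho.
\end{equation*}
We estimate the integral in \eqref{eq: square} over $\{\rho<\epsilon\}$. The term $|\Phi'_\rho-W/\rho|^2$ vanishes when $\rho<\lambda$, and equals $\rho^{-2}$ when $\rho>\lambda$. So it contributes at most $N\epsilon$. Next, $|\Phi'_z|\leq|\Phi_z(\epsilon,z)|+|s_z|$, where $|s_z|=1/\lambda$ on $\{\rho<\lambda<\epsilon\}$ and $s_z=0$ elsewhere. This term contributes at most $\epsilon^2F(\epsilon)+N\epsilon$. Since $E_v^{\epsilon,\infty}\leq E_v$, the inequality follows. The same computation bounds $E_v(\Theta)$.
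\end{proof}

\begin{lem}\label{lem: minimum}
If $v$ is stable, then $\cE(v)=E_v(\Phi_v)$. The function $\cB_\mu=\int b_\eta\,d\mu(\eta)$ satisfies $\cB_\mu(P_v)\leq\cE(v)+2\leq C$.
\end{lem}

\begin{proof}
A map of finite energy has $\int_0^1\rho F\,d\rho<\infty$, and so $\epsilon^2F(\epsilon)\to0$ along a sequence. By Lemma~\ref{lem: extension} with $v'=v$, it is therefore enough to compare $\Phi=\Phi_v$ with tame maps $\Phi'=\exp_\Phi S$. For these, $S$ is bounded. The functional $E^{\epsilon,R}_v$ is convex along geodesic homotopies, so
\begin{equation*}
E_v^{\epsilon,R}(\Phi')-E_v^{\epsilon,R}(\Phi)\geq\int_{\rho=\epsilon}\langle W-\rho\Phi_\rho,S\rangle\,dz+\int_{\rho=R}\langle\rho\Phi_\rho-W,S\rangle\,dz.
\end{equation*}
Both integrands are bounded. They tend to zero almost everywhere, by Proposition~\ref{prop: regularity} and Lemma~\ref{lem: end}. This proves the first claim. The second follows from \eqref{eq: square}, since $\Phi(1,z)$ lies within distance $1$ of $P_v$.
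\end{proof}

\begin{lem}\label{lem: compactness}
Let $v_k\to v$, with each $v_k$ stable.
\begin{enumerate}
\item If $v$ is stable, then $\Phi_{v_k}\to\Phi_v$ locally smoothly off the axis.
\item If $v$ is semistable but not polystable, and $p$ is its line of degree zero, then $b_p(P_{v_k})\to-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $P_{v_k}$ is bounded. By Proposition~\ref{prop: Schwarz}, a subsequence of $\Phi_{v_k}$ converges to a harmonic map. The bounds of Lemma~\ref{lem: upper} pass to the limit. By \eqref{eq: tame} and the remark following it, the limit is tamed by $(v,\beta,\xi)$.

Next we make an observation. Let $\mu_k\to\mu$ be positive measures supported in $\{a,b,c,\xi\}$, and suppose that each atom of $\mu$ has less than half of the total mass. Then any sequence $P_k$ with $\cB_{\mu_k}(P_k)\leq C$ is bounded. Otherwise, by convexity, $\cB_\mu$ is bounded above on a ray towards some $\eta$. But its asymptotic slope on this ray is $\mu(\RP^1)-2\mu(\{\eta\})>0$.

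Part (1) follows from these two remarks, Lemma~\ref{lem: minimum} and uniqueness. In part (2), the line $p$ is unique because $v$ is not split. Suppose that $b_p(P_{v_k})$ is bounded below along a subsequence. The observation then applies to $\mu_k-\epsilon\delta_p$ for small $\epsilon>0$, so this subsequence of $P_{v_k}$ is bounded. We obtain a harmonic map tamed by $(v,\beta,\xi)$, contradicting Theorem~\ref{thm: KH}.
\end{proof}

\begin{lem}\label{lem: continuity}
If $v_k\to v$, then $\limsup\cE(v_k)\leq\cE(v)$. If in addition each $v_k$ is stable and $(b_{v(z)}-b_{v_k(z)})(P_{v_k})\leq C$ for all $z$, then $\cE(v_k)\to\cE(v)$.
\end{lem}

\begin{proof}
For the first claim, apply Lemma~\ref{lem: extension} with $v'=v_k$ to any $\Phi$ with $E_v(\Phi)<\infty$. Let $k\to\infty$, and then let $\epsilon\to0$ along a sequence with $\epsilon^2F(\epsilon)\to0$.

For the second, fix $n\geq1$. By Proposition~\ref{prop: Schwarz} there is an $\epsilon_k\in[e^{-2n},e^{-n}]$ at which $\Phi_{v_k}$ satisfies $\epsilon_k^2F(\epsilon_k)\leq1/n$. On $\{\rho=\epsilon_k\}$, the map $\Phi_{v_k}$ lies within $2n+1$ of $P_{v_k}$. Lemma~\ref{lem: extension} gives
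\begin{equation*}
\cE(v)\leq\cE(v_k)+(C+4n+2)\,|\{v_k\neq v\}|+\frac1n+2Ne^{-n}.
\end{equation*}
Now let $k\to\infty$, and then $n\to\infty$.
\end{proof}

We also need to pass to the limit in the cone angles.

\begin{lem}\label{lem: corner}
Let $\Phi_k,\Psi_k$ be harmonic maps in a fixed ball about $0\in\R^3$. Suppose that, for each $k$, they are tame with the same rods, and that $|d\Phi_k|+|d\Psi_k|\leq C/\rho$. Suppose that they converge off the axis to maps $\Phi,\Psi$, with $d(\Phi,\Psi)\to0$ at the origin. Then, at any sequence of corners tending to $0$, the values of $\theta_p-\theta_q$ for $\Phi_k$ and for $\Psi_k$ differ by $o(1)$.
\end{lem}

\begin{proof}
The function $d_k=d(\Phi_k,\Psi_k)$ is subharmonic across the axis, and $d_k\leq C(1+|\log\rho|)$. By the mean value inequality and dominated convergence,
\begin{equation*}
\limsup_{k\to\infty}\sup_{B_r}d_k\leq8\sup_{B_{2r}}d(\Phi,\Psi).
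\end{equation*}
The right hand side tends to zero with $r$. Since $b_p$ is $1$-Lipschitz, the lemma follows from \eqref{eq: angles}.
\end{proof}

\begin{prop}\label{prop: variation}
Let $v$ be stable, and consider a corner with $p$ on its left and $q$ on its right. Let $v_t$ be obtained by moving this corner a distance $t$ to the right. For small $|t|$ the function $\cE(v_t)$ is $C^1$, and
\begin{equation*}
\frac d{dt}\cE(v_t)=2(\theta_p-\theta_q).
\end{equation*}
\end{prop}

\begin{proof}
Let $\zeta(z)$ equal $1$ near the corner and vanish near the other corners, with support in the two adjacent rods. Let $\phi(\rho)$ equal $1$ for $\rho\leq1/2$ and vanish for $\rho\geq1$. With $\Phi=\Phi_v$, define $\Phi^t$ by
\begin{equation*}
\Phi^t(\rho,z+t\phi\zeta)=\Phi(\rho,z).
\end{equation*}
After changing variables, the energy density on $\{\rho\leq1/2\}$ becomes $|\Phi_\rho|^2(1+t\zeta')+|\Phi_z|^2(1+t\zeta')^{-1}$. The boundary term at $\rho=\epsilon$ acquires the factor $1+t\zeta'$. Since $\Phi_z$ is bounded on the support of $\zeta'$, the second derivative in $t$ of $E^{\epsilon,R}_{v_t}(\Phi^t)$ is bounded independently of $\epsilon$. By \eqref{eq: harmonic} and \eqref{eq: nu}, the first derivative at $t=0$ is
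\begin{equation*}
\int_{\rho=\epsilon}\left(\zeta\rho\langle\Phi_\rho,\Phi_z\rangle+\zeta'b_{v(z)}(\Phi)\right)dz=\int_{\rho=\epsilon}\zeta'\left(b_{v(z)}(\Phi)-\log\rho-2\nu\right)dz.
\end{equation*}
By \eqref{eq: angles}, this tends to $2(\theta_p-\theta_q)$ as $\epsilon\to0$. Hence, for $t$ of either sign,
\begin{equation*}
\cE(v_t)\leq\cE(v)+2t(\theta_p-\theta_q)+O(t^2).
\end{equation*}
The same inequality holds with any nearby $v_{t_0}$ in place of $v$.

By Lemmas~\ref{lem: compactness} and~\ref{lem: continuity}, $\cE(v_t)$ is continuous. So is $\theta_p-\theta_q$, by Lemma~\ref{lem: corner} applied after translating the corner to the origin. Thus $\cE(v_t)-2\int_0^t(\theta_p-\theta_q)$ is continuous, and has non-positive upper Dini derivatives in both directions. It is therefore constant.
\end{proof}

\section{Removing the cone angles and the proof of Theorem~\ref{thm: main}}\label{sec: proof}

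Fix a cyclic word $v_1,\dots,v_N$ in the three colors, with consecutive letters distinct. The main result of this section is

\begin{prop}\label{prop: balanced}
There are positive rod lengths for this word, and a balanced harmonic map tamed by the resulting structure $(v,\beta,\xi)$.
\end{prop}

We first dispose of the linear case, which is that of \cite{KRWY}. Suppose that the word uses only two colors $p,q$, and that $\beta=0$ or $\xi=q$. Give the rods of color $p$ length $(1+\beta)/N$, and the others length $(1-\beta)/N$. This structure is split. The reflections in the midpoints of the rods preserve $U_p$, and permute the corners transitively. So, for the map \eqref{eq: split}, $\theta_p-\theta_q$ has the same value at every corner. This value vanishes for a suitable $t$.

We exclude this case from now on. Let $D$ be the set of lengths $\ell_j\geq0$, with $\sum\ell_j=1$, for which $\deg\eta\leq0$ for all $\eta$. Since $\beta<1$, no point of $D$ uses only one color. Each point therefore defines a rod structure, after we discard the empty rods and merge neighbors of equal color.

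The set $D$ is compact, and it contains a stable point. Indeed, if $\beta=0$ or if $\xi$ is not a color of the word, we give each color of the word the same total length. Otherwise, we give $\xi$ a small total length, and divide the rest equally between the other two colors. By Lemmas~\ref{lem: minimum} and~\ref{lem: continuity}, $\cE$ attains a finite maximum on $D$.

\begin{lem}\label{lem: wall}
Every maximizer is stable.
\end{lem}

\begin{proof}
Let $v$ be a maximizer. Suppose first that $v$ is split, with colors $p$ and $q$. The word then contains the third color $w$, on an empty rod. Say that the nearest non-empty rod to its left has color $q$. Transfer half of the length of that rod to the empty one, and call the result $v'$. Then $v'\in D$ still has $\deg p=0$, and it is not split.

Given $\Phi\in\cA$, let $\Phi'=\diag(e^{b_p(\Phi)},e^{-b_p(\Phi)})$ in the basis $p,q$. This lies in $\cA$, because $\beta=0$ or $\xi\in\{p,q\}$. By \eqref{eq: Busemann},
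\begin{equation*}
|d\Phi'|\leq|d\Phi|,\qquad b_p(\Phi')=b_p(\Phi),\qquad b_q(\Phi')\leq\min(b_q(\Phi),b_w(\Phi)).
\end{equation*}
Hence $E_v(\Phi')\leq E_{v'}(\Phi)$, and $v'$ is also a maximizer. So it is enough to rule out maximizers which are semistable but not polystable.

Let $v$ be such a maximizer, and let $p$ be its line of degree zero. Since $\beta<1$, the line $p$ is the color of some rod. Let $q$ be the color of the next rod to the right. Move the corner between them a distance $t>0$ to the left. For small $t$ the result $v_t$ is stable and lies in $D$. By Lemma~\ref{lem: compactness}, $b_p(P_{v_t})\to-\infty$ as $t\to0$.

At the moving corner $U_p-s_0$ is bounded, uniformly in $t$. By \eqref{eq: angles} and Lemma~\ref{lem: upper},
\begin{equation*}
\theta_p-\theta_q\leq b_p(P_{v_t})+C<0
\end{equation*}
for small $t$. Proposition~\ref{prop: variation} shows that $\cE(v_t)$ is strictly increasing in $t$. On the other hand, $(b_p-b_q)(P_{v_t})\leq2b_p(P_{v_t})\leq0$, so $\cE(v_t)\to\cE(v)$ by Lemma~\ref{lem: continuity}. Therefore $\cE(v_t)>\cE(v)$, a contradiction.
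\end{proof}

\begin{lem}\label{lem: insertion}
Let $v$ be stable. Suppose that $v=p$ just to the left of $0$, and $v=q$ just to the right, where $p=q$ is allowed. Let $w$ be a color different from $p$ and $q$, and let $v_t$ be obtained by giving the interval $[-t,0]$ the color $w$. Then $\cE(v_t)>\cE(v)$ for small $t>0$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem: compactness} and~\ref{lem: continuity}, $\Phi_{v_t}\to\Phi_v$ and $\cE(v_t)\to\cE(v)$. By Proposition~\ref{prop: variation}, it suffices to show that $\theta_p<\theta_w$ at the corner $z=-t$.

Suppose first that $p=q$. Near the origin, the potential of $v_t$ is
\begin{equation*}
U_p=\log\rho+\sinh^{-1}\frac{z+t}\rho-\sinh^{-1}\frac z\rho+O(1).
\end{equation*}
Then \eqref{eq: angles} and Lemma~\ref{lem: upper} give $\theta_p-\theta_w\leq\log t+C$, which is negative for small $t$.

Now suppose that $p\neq q$, so that $w=-(p+q)$. By Proposition~\ref{prop: regularity} there is an $L>0$ such that the distance from $\Phi_v$ to
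\begin{equation*}
\Psi=\diag\left(L^2e^{s_0},L^{-2}e^{-s_0}\right)
\end{equation*}
tends to zero at the origin. Let $R_1,R_2$ be the distances in $\R^3$ to the points $z=-t$ and $z=0$ of the axis. For $n_1,n_2>0$ with $n_1+n_2=1$, consider the Ricci-flat Gibbons-Hawking metric
\begin{gather*}
V^{-1}(d\psi+A\,d\phi)^2+V(d\rho^2+dz^2+\rho^2d\phi^2),\\
V=\frac{n_1}{2R_1}+\frac{n_2}{2R_2},\qquad A=\frac{n_1(z+t)}{2R_1}+\frac{n_2z}{2R_2}.
\end{gather*}
It has the form \eqref{eq: metric}. Its harmonic map is $\Psi_t=A+i\rho V$ in half-plane coordinates, so $|d\Psi_t|\leq C/\rho$. The vector field $\del_\phi-A\del_\psi$ is constant along each of the three rods, and closes up there with cone angle $2\pi$. From left to right, its values are
\begin{equation*}
k_-=\del_\phi+\tfrac12\del_\psi,\qquad k_0=n_2k_-+n_1k_+,\qquad k_+=\del_\phi-\tfrac12\del_\psi.
\end{equation*}
Make the unimodular identification $p=Lk_-$, $q=L^{-1}k_+$, and choose $n_2/n_1=L^2$. Then $p+q=(L+L^{-1})k_0$. So $\Psi_t$ is tame near the origin with the same rods as $\Phi_{v_t}$, and it has $e^{\theta_p}=L$ and $e^{\theta_w}=L+L^{-1}$.

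As $t\to0$ the two centers merge, the metric becomes flat, and $\Psi_t\to\Psi$. By Lemma~\ref{lem: corner}, the cone angles of $\Phi_{v_t}$ satisfy
\begin{equation*}
\theta_w-\theta_p\longrightarrow\log(1+L^{-2})>0.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: balanced}]
Let $\ell$ be a maximizer. It is stable by Lemma~\ref{lem: wall}. Suppose that some rod is empty. Take a maximal block of consecutive empty rods, and let $p,q$ be the colors of the rods to its left and right.

If the block contains a color different from $p$ and $q$, then Lemma~\ref{lem: insertion} gives a point of $D$ with larger energy, which is impossible. This covers the case $p=q$, since the first letter of the block differs from $p$.

Otherwise $p\ne q$ and the block reads $q,p,\dots,q,p$. Transfer half of the length of the rod on its left to the second rod of the block. This does not change the rod structure. But there is now an empty rod of color $q$ between two non-empty rods of color $p$, and we have just seen that this is impossible.

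Hence every $\ell_j$ is positive, and each corner can be moved in both directions within $D$. By Proposition~\ref{prop: variation}, $\Phi_v$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $(M,g)$ be a periodic toric instanton. By Proposition~\ref{prop: structure} and Lemma~\ref{lem: end}, $M=X^\circ$ and the end is asymptotically Kasner. By Corollary~\ref{cor: dictionary}, $\Phi$ is tame and balanced. Its parabolic structure is polystable by Proposition~\ref{prop: CW}, so $\beta<1$. Proposition~\ref{prop: obstruction} and \eqref{eq: topology} give $|\Sigma_j^2|\leq1$. This proves (1). Part (2) follows from Proposition~\ref{prop: balanced} and Corollary~\ref{cor: dictionary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
If $X^\circ$ carries a complete invariant Ricci-flat metric, then it is a periodic toric instanton. Theorem~\ref{thm: main} and \eqref{eq: topology} give $3|\tau|\leq N=\chi$. The toric manifolds satisfying this inequality are exactly those listed.

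Conversely, let $X$ be on the list. Since $\chi\equiv\tau$ modulo $2$, the numbers $N_\pm=(\chi\pm3\tau)/2$ are non-negative integers. Choose a cyclic sequence of signs $\epsilon_j$, with $N_+$ plus signs and $N_-$ minus signs. If $X$ is spin, let the signs alternate. Otherwise, list all the plus signs first. The signs then fail to alternate, since $\tau\neq0$ or $\chi\geq4$.

Starting from $a$, step forwards or backwards in the cycle $a,b,c$ according to $\epsilon_j$. The word closes up, because $\sum\epsilon_j=3\tau$. We have $\det(v_j,v_{j+1})=\epsilon_j$, and \eqref{eq: topology} gives $\Sigma_j^2=(\epsilon_{j-1}+\epsilon_j)/2$. The toric manifold of this word therefore has the same Euler characteristic, signature and parity as $X$, and so is diffeomorphic to $X$. Now apply part (2) of Theorem~\ref{thm: main}.
\end{proof}

\section{Appendix}

We prove Proposition~\ref{prop: regularity}. All estimates are on compact subsets of a neighborhood of the corner and its two open rods. In the coordinates \eqref{eq: Fermi} the metric of $\HH$ is $d\delta^2+\cosh^2\delta\,ds^2$. The harmonic map equations are
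\begin{equation}\label{eq: system}
\Delta u=-2\tanh\delta\;\nabla\delta\cdot\nabla s,\qquad\Delta\delta=\sinh\delta\cosh\delta\,|\nabla s|^2.
\end{equation}
By tameness, $u$ and $\delta$ are bounded and $|d\Phi|\leq C/\rho$.

\begin{lem}\label{lem: Holder}
There is an $\alpha\in(0,1/2)$ such that $|\delta|\leq C\rho^\alpha$.
\end{lem}

\begin{proof}
Each entry of the matrix $\Phi$ satisfies $\Delta\Phi_{ij}=|d\Phi|^2\Phi_{ij}$. Thus $y=|\sinh\delta|$ satisfies $\Delta y\geq|d\Phi|^2y$, and is subharmonic across the axis.

Let $B_R$ be a ball centered on the axis, and normalize $y$ so that $\sup_{B_R}y=1$. Inside $B_{R/2}$ there is a ball $B'$ of radius $R/8$, centered on the axis at distance at least $R/4$ from the corner. On $B'$, a constant multiple $w$ of one of the diagonal entries of $\Phi$ satisfies $\rho/R\leq w\leq C\rho/R$. The function $(y-w/\epsilon)^+$ is subharmonic and at most $1$, and it vanishes where $\rho\geq\epsilon R$. By the Poisson formula it is at most $C\epsilon^2$ on $\frac12B'$.

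Fixing $\epsilon$ small, we find that $y\leq1/2$ on a definite fraction of $B_{R/2}$. The mean value inequality then gives $\sup_{B_{R/4}}y\leq1-c_0$, for a fixed $c_0>0$. The lemma follows by iteration.
\end{proof}

\begin{lem}\label{lem: linear}
We have $|\delta|\leq C\rho$ and $|\nabla\delta|\leq C$. Moreover, $u$ is of class $C^{1,\gamma}$ on $\R^3$ for every $\gamma<1$.
\end{lem}

\begin{proof}
Interior estimates for \eqref{eq: system}, on balls of radius $\rho/2$, give $|\nabla\delta|\leq C\rho^{\alpha-1}$. So $\Delta u=O(\rho^{2\alpha-2})$. The Newtonian potential of such a function is $C^{2\alpha}$, and $u$ is bounded, so $u\in C^{2\alpha}$. Interior estimates now give $|\nabla u|\leq C\rho^{2\alpha-1}$. Hence $|\nabla s|^2\geq\rho^{-2}(1-C\rho^{2\alpha})$.

For $\rho\leq\rho_0$ small, the function $w=\rho-\rho^{1+\alpha}+(z-z_0)^2$ therefore satisfies
\begin{equation*}
\Delta w=\rho^{-1}-(1+\alpha)^2\rho^{\alpha-1}+2\leq|\nabla s|^2w.
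\end{equation*}
On the other hand, $\Delta|\delta|\geq|\nabla s|^2|\delta|$. The maximum principle on the cylinder $\{\rho<\rho_0,\ |z-z_0|<\rho_0\}$ gives $|\delta|\leq Cw$. Setting $z=z_0$, we get $|\delta|\leq C\rho$. Then $\nabla\delta$ and $\Delta u$ are bounded, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: regularity}]
We pass to the coordinates $(r_1,r_2)$, and from now on take gradients with respect to $dr_1^2+dr_2^2$. Let $\Delta_k$ be the Laplacian of $\R^k\times\R^k$, acting on functions of the two radii. Let $D=r_1^{-1}\del_1-r_2^{-1}\del_2$, and $\psi=\delta/\rho$. The system \eqref{eq: system} becomes
\begin{align}
\Delta_2u&=-\frac{\tanh\delta}\delta\left(D(\delta^2)+\nabla(\delta^2)\cdot\nabla u\right),\label{eq: u}\\
\Delta_4\psi&=\frac{\sinh2\delta-2\delta}{2\delta^3}(r_1^2+r_2^2)\psi^3+\frac{\sinh2\delta}{2\delta}\left(2Du+|\nabla u|^2\right)\psi.\label{eq: psi}
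\end{align}
Since $\delta^2=r_1^2r_2^2\psi^2$, the right hand side of \eqref{eq: u} is a smooth function of $r_i^2$, $\psi$ and $r_i\del_i\psi$, and of the products $r_i\del_iu$.

By Lemma~\ref{lem: linear}, $Du=2u_z-2zu_\rho/\rho=O(\rho^{\gamma-1})$ for every $\gamma<1$. So the right hand side of \eqref{eq: psi} lies in every $L^m_{loc}(\R^8)$. As $\psi$ is bounded and $\{\rho=0\}$ has codimension four, the equation holds across this set, and $\psi\in C^{1,\gamma}$.

We use two consequences of Taylor's formula. A function of the radii is $C^{m,\gamma}$ on $\R^k\times\R^k$ if and only if its even extension to the $(r_1,r_2)$-plane is $C^{m,\gamma}$. For such functions, $D$ maps $C^{m+1,\gamma}$ to $C^{m-1,\gamma}$. Now suppose that $u,\psi\in C^{m,\gamma}$. Schauder estimates for \eqref{eq: u} give $u\in C^{m+1,\gamma}$, and then \eqref{eq: psi} gives $\psi\in C^{m+1,\gamma}$. By induction $u$ and $\psi$ are smooth and even. By Whitney's theorem they are smooth functions of $(r_1^2,r_2^2)$.

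It remains to treat $\sigma$. In the coordinate $w=r_1+ir_2$, for which $z+i\rho=w^2/2$, equation \eqref{eq: nu} reads
\begin{equation*}
2\rho_w\sigma_w=\rho_{ww}+\frac\rho2\langle\Phi_w,\Phi_w\rangle-\frac{\rho_w^2}{2\rho},
\end{equation*}
where the inner product is extended bilinearly. Substituting $\rho_w=-iw/2$ and $\del_ws_0=i\bar w/(2\rho)$, we find
\begin{equation}\label{eq: sigma}
2w\,\sigma_w=-\bar w\,u_w+i\rho\left(\delta_w^2+u_w^2+s_w^2\sinh^2\delta\right).
\end{equation}
The right hand side is smooth in $(r_1,r_2)$, and is $O(|w|^2)$. So the even extension of $\sigma$ is smooth away from $w=0$, and is bounded near $w=0$. By \eqref{eq: Gauss},
\begin{equation*}
-4(\del_1^2+\del_2^2)\sigma=|\nabla\delta|^2+|\nabla s|^2\sinh^2\delta+2Du+|\nabla u|^2.
\end{equation*}
The right hand side is smooth, and hence so is $\sigma$. Finally, \eqref{eq: sigma} gives $2\sigma_w=u_w$ on $\{r_1=0\}$, and $2\sigma_w=-u_w$ on $\{r_2=0\}$. Thus $\theta_p$ and $\theta_q$ are constant.
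\end{proof}

\end{document}
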